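\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}{{\sc Problem}}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\wt}{\widetilde}
\newcommand{\lcal}{\mathcal{L}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\lfrak}{\mathfrak{l}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Prob}{\operatorname{Prob}}
\def\phi{\varphi}

\begin{document}
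\title[Mirrors and Fourier coefficients]{Mirrors and lower bounds for Fourier coefficients of restrictions of eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the restriction of an individual Laplace eigenfunction $\phi$ of a compact hyperbolic surface $M$ to a geodesic arc $H$. If the reflection in $H$ and $\pi_1(M)$ generate a discrete group, then infinitely many eigenfunctions vanish on $H$. We prove that in all other cases every eigenfunction of large frequency $\lambda$ satisfies
$$\|\phi\|_{L^2(H)}\geq c\,(\log\lambda)^{-3}\|\phi\|_{L^2(M)},$$
and that the logarithm can be dropped when $M$ and $H$ are defined by algebraic numbers. If $H$ is closed, the same bounds hold for the $\ell^2$ norm of the Fourier coefficients in any macroscopic window of allowed modes. No subsequence is removed, no Hecke symmetry is assumed, and the normal derivative is not observed. The proof rests on a density theorem for the isometries generated by geodesics which reflect off $H$.
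\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M=\Gamma\backslash\HH$ be a compact, connected, oriented hyperbolic surface, where $\Gamma$ is a torsion-free cocompact lattice in $G=PSL_2(\R)$. Throughout, $\phi$ is an arbitrary eigenfunction,
$$(\Delta+\lambda^2)\phi=0,\qquad \int_M|\phi|^2\,dV=1,$$
which we also regard as a $\Gamma$-invariant function on $\HH$. Let $H\subset M$ be a geodesic arc, that is, the image of a compact segment of positive length of a line $\ell\subset\HH$. Integrals over $H$ are taken in the arc-length parameter $s$ of the segment. When $H$ is a closed geodesic of length $L$, the restriction has a Fourier expansion
\begin{equation}\label{FOURIER}
\phi|_H(s)=L^{-1/2}\sum_{n\in\Z}a_n(\phi)\,e^{2\pi ins/L}.
\end{equation}

The coefficients $a_n(\phi)$ are classical objects in the theory of automorphic forms. They are negligible outside the allowed range $2\pi|n|\leq(1+\epsilon)L\lambda$. Wyman, Xi and Zelditch \cite{WXZ} obtained asymptotics for their squares, on general manifolds, after averaging over the eigenfunctions. They ask how the mass of an \emph{individual} eigenfunction is shared among the allowed modes; for chaotic geodesic flows, equipartition is expected. They also ask when the restriction of an eigenfunction can be an eigenfunction of $H$.

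Quantum ergodic restriction \cite{TZ13,DZ13} addresses the first question along a subsequence of density one. For the full sequence, even a lower bound on the total mass $\sum_n|a_n(\phi)|^2$ is a problem. Dyatlov and Jin \cite{DJ} proved that every eigenfunction has mass bounded below on every open set. Galkowski and Zelditch \cite{GZ} deduced a uniform lower bound for the Cauchy data $(\phi,\lambda^{-1}\partial_\nu\phi)$ on a curve. But two waves cross $H$ at each tangential frequency, one from each side, and they may cancel in $\phi|_H$. Propagation of singularities does not see this cancellation. In this article we show that, for geodesics, complete cancellation requires a symmetry.

\subsection{Mirrors and lower bounds}
Let $\wt G=PGL_2(\R)$ be the full isometry group of $\HH$, let $R\in\wt G$ be the reflection in $\ell$, and put
$$\Lambda=\langle\Gamma,R\rangle\subset\wt G.$$

\begin{definition}\label{MIRRORDEF}
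We call $H$ a \emph{mirror} if $\Lambda$ is discrete. We call the pair $(M,H)$ \emph{algebraic} if, after a conjugation, $R$ and all elements of $\Gamma$ are represented by matrices with algebraic entries. We put
$$\kappa(\lambda)=\begin{cases}1,&\text{if $(M,H)$ is algebraic},\\(\log\lambda)^{-3},&\text{otherwise}.\end{cases}$$
\end{definition}

Mirrors lie on finitely many closed geodesics of $M$, and infinitely many eigenfunctions vanish on each of them. The algebraic pairs include all closed geodesics on a dense set of surfaces in moduli space, among them all arithmetic surfaces. See Section \ref{SHARPSECT} for these facts.

\begin{theorem}\label{main1}
Let $H$ be a geodesic arc which is not a mirror. Then there exist $c,\lambda_0>0$ such that every eigenfunction with $\lambda\geq\lambda_0$ satisfies
$$\|\phi\|_{L^2(H)}\geq c\,\kappa(\lambda)\qquad\text{and}\qquad\|\lambda^{-1}\partial_\nu\phi\|_{L^2(H)}\geq c\,\kappa(\lambda).$$
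\end{theorem}

\subsection{Distribution of the Fourier coefficients}
The lower bound can be localized to any window of slopes.

\begin{theorem}\label{main2}
Let $H$ be a closed geodesic of length $L$ which is not a mirror, and let $-1<c_1<c_2<1$. Then there exist $c,C,\lambda_0>0$ such that every eigenfunction with $\lambda\geq\lambda_0$ satisfies
\begin{equation}\label{WINDOW}
c\,\kappa(\lambda)^2\;\leq\sum_{n:\;c_1\lambda\leq 2\pi n/L\leq c_2\lambda}|a_n(\phi)|^2\;\leq\;C.
\end{equation}
\end{theorem}

The upper bound is standard. For algebraic pairs, \eqref{WINDOW} is macroscopic equipartition up to constants, for every eigenfunction. The second question above now has a complete answer in this setting.

\begin{corollary}\label{EIGCOR}
Let $H$ be any closed geodesic, mirror or not, and fix $-1<c_1<c_2<1$. If $\lambda$ is large and all coefficients in the window \eqref{WINDOW} vanish, then $\phi|_H\equiv0$. In particular, for large $\lambda$, the restriction $\phi|_H$ is never a non-zero eigenfunction of $H$.
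\end{corollary}

\subsection{Geometric objects: reflected geodesics}
Let $X$ be the space of oriented lines in $\HH$. We identify $x\in X$ with its pair of endpoints $(x_+,x_-)$ in $\partial\HH$. Let $O\subset X$ be a non-empty open set with $RO=O$. In the application, $O$ consists of the lines which cross a given segment of $\ell$ at a given range of angles.

\begin{definition}\label{DOMDEF}
For $g\in\wt G$, let $D(g)$ be the set of $x\in X$ for which there is a factorization $g=s_N\cdots s_1$, with $s_j\in\Gamma\cup\{R\}$, such that
$$s_{j-1}\cdots s_1x\in O\quad\text{whenever } s_j=R.$$
For open $W\subset X$, put $\lcal(W)=\{g\in G: W\subset D(g)\}$.
\end{definition}

The sets $D(g)$ are open. On $M$, such a factorization describes a broken geodesic which runs forward or backward in time and is reflected at some of its crossings with $H$.

\begin{theorem}\label{main3}
Suppose that $\Lambda$ is not discrete. Then for every $O$ as above there is a non-empty open set $W\subset X$ such that $\lcal(W)$ is dense in a neighborhood of the identity of $G$.
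\end{theorem}

Density of $\Lambda\cap G$ is elementary. The content of the theorem is that the elements can be defined on one common open set, although each long flight between two reflections is available only on an exponentially thin strip of lines.

\subsection{Outline of the proof}
Put $h=\lambda^{-1}$. If $\phi$ is small on $H$, then $\phi\circ R+\phi$ has small Cauchy data, and so it is microlocally small on $O$. Hence $\phi\circ g\approx\phi$ on $W$ for each $g\in\lcal(W)$ (Section \ref{REDSECT}).

Theorem \ref{main3} is proved in Section \ref{DENSESECT}. If it failed, the broken geodesics would define an increasing union of finite equivalence relations. A boundary argument then shows that a certain representation of $\Lambda\cap G$ over a local field extends continuously to $G$, which is false.

Given Theorem \ref{main3}, iterated commutators produce a word of length $O(|\log h|^3)$ which moves points by about one wavelength. A wave cannot be invariant under such a motion, and this gives the logarithmic bound (Section \ref{LOGSECT}). For algebraic pairs we replace the single word by a random walk and use the Bourgain--Gamburd method, which removes the logarithm (Section \ref{ALGSECT}). In both cases the theorem of Dyatlov and Jin supplies the mass of $\phi$ on $W$. The results that we quote are stated in the Appendix.

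\subsection{Related results and problems}

\subsubsection{Lower bounds for restrictions}
Toth and Zelditch \cite{TZ21} obtained lower bounds for Dirichlet data on asymmetric curves along subsequences, and applied them to nodal intersections. For the full sequence, Jung \cite{J} obtained exponentially small lower bounds on distance circles and closed horocycles. On the modular surface, Ghosh, Reznikov and Sarnak \cite{GRS} obtained nearly sharp lower bounds for Hecke--Maass forms on closed horocycles, and for even forms on the axis of symmetry. For a closed geodesic on an arithmetic surface, $R$ commensurates $\Gamma$, and one can argue on a finite cover with \cite{DJ} and a Hecke operator. In general there is no such cover. We know of no earlier polynomial lower bound, valid for all eigenfunctions, for the Dirichlet data on a geodesic whose reflection does not commensurate $\Gamma$.

On flat tori the analogous lower bound, for curved hypersurfaces, is a conjecture of Bourgain and Rudnick, who proved it in dimensions two and three \cite{BR}. See \cite{WuX} for recent work on integrable systems.

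\subsubsection{Sources of the methods}
Section \ref{DENSESECT} adapts the boundary method of Margulis, in the form given by Zimmer \cite{Zi} and Bader--Furman \cite{BF}. The link between non-discreteness and non-amenability goes back to Zimmer and to Carri\`ere--Ghys \cite{CG}. Lemma \ref{SK} is a version of the Solovay--Kitaev construction \cite{DN}. Section \ref{ALGSECT} follows Bourgain--Gamburd \cite{BG}, Bourgain--Yehudayoff \cite{BY} and Boutonnet--Ioana--Salehi Golsefidy \cite{BIS}. The local spectral gap theorem of \cite{BIS} does not apply directly, because $\lcal(W)$ is not a group. We use the flattening theorem of that paper instead.

\subsubsection{What remains open}
We do not prove an asymptotic formula for the sums \eqref{WINDOW}, and we do not treat curved arcs or variable curvature. Algebraicity is used only for a Diophantine inequality in Lemma \ref{ESCAPE}.

\begin{prob}
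Does Theorem \ref{main1} hold with $\kappa=1$ for every arc which is not a mirror?
\end{prob}

\section{Sharpness and examples}\label{SHARPSECT}

The hypothesis of Theorem \ref{main1} is necessary, and it excludes few arcs.

\begin{proposition}
If $H$ is a mirror, then infinitely many linearly independent eigenfunctions vanish on $H$, and infinitely many have vanishing normal derivative on $H$. All mirrors of $M$ lie on finitely many closed geodesics.
\end{proposition}

\begin{proof}
If $\Lambda$ is discrete, it contains $\Gamma$ with finite index. The functions satisfying $u\circ g=\operatorname{sgn}(\det g)\,u$ for all $g\in\Lambda$ form an infinite-dimensional closed subspace of $L^2(M)$ which reduces $\Delta$. It is spanned by eigenfunctions, and these are odd across $\ell$. For the normal derivative, use the $\Lambda$-invariant functions.

The area of a hyperbolic orbifold has a universal positive lower bound, so $[\Lambda:\Gamma]$ is bounded in terms of $M$. Hence $R$ normalizes one of finitely many finite-index subgroups of $\Gamma$. Each corresponding cover has finitely many isometries, and the fixed set of a reflection is a finite union of closed geodesics.
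\end{proof}

Suppose that $\Gamma$ has algebraic entries and that $\ell$ is the axis of $\gamma\in\Gamma$. Then $R$ is represented by $\gamma-\frac12(\tr\gamma)I$, so $(M,H)$ is algebraic. Arithmetic lattices have algebraic entries after conjugation. So do the surfaces whose Fenchel--Nielsen coordinates are logarithms of algebraic numbers, and these are dense in moduli space.

\section{Reduction to an approximate symmetry}\label{REDSECT}

Unlabelled norms are those of $L^2(\HH)$. Symbols $a,b$ belong to $C_0^\infty(T^*\HH)$, and $\Op(a)$ is a semiclassical quantization with compactly supported kernel. We say that $a$ \emph{lies over} $W\subset X$ if every point of $\supp a\cap S^*\HH$ is cotangent to a line in $W$. The letter $K$ denotes a sufficiently large compact subset of $\HH$, independent of $h$. Note that $\|\phi\circ g\|_{L^2(K)}\leq C_K$ for all $g\in\wt G$.

\subsection{Cauchy data}
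In Fermi coordinates $(s,r)$ along $\ell$, the metric is $dr^2+\cosh^2r\,ds^2$ and $R(s,r)=(s,-r)$. Fix a non-zero $\beta\in C_0^\infty((-1,1))$, and fix $\chi\in C_0^\infty(\R)$ equal to $1$ on an open interval $I_0$. For a function $f$ on $\ell$, put
$$\ncal(f)=\|\chi\,\beta(hD_s)\,\chi f\|_{L^2(\R)}.$$
Let $O$ be the set of lines which cross $\ell$ at a point $s\in I_0$ with tangential momentum $\eta$ such that $\beta(\eta)\neq0$. It is open and $R$-invariant.

\begin{lemma}\label{CAUCHY}
If $(h^2\Delta+1)\psi=0$ on $\HH$ and $a$ lies over $O$, then
$$\|\Op(a)\psi\|\leq C\big(\ncal(\psi|_\ell)+\ncal(h\partial_r\psi|_\ell)+h\|\psi\|_{L^2(K)}\big).$$
\end{lemma}

\begin{proof}
Normalize $\|\psi\|_{L^2(K)}=1$. By elliptic regularity, derivatives and traces of $\psi$ on smaller sets are polynomially bounded in $h^{-1}$. By propagation (Appendix, (A1)) and a partition of unity, we may assume that $a$ is supported near a covector with $r=0$, $s=s_0\in I_0$ and $\beta(\eta)\neq0$. Take $\chi_0,\chi_1\in C_0^\infty(I_0)$ with $\chi_0(s_0)=1$ and $\chi_1=1$ near $\supp\chi_0$. Put
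$$f(r)=\beta(hD_s)\,\chi\,(\cosh r)^{1/2}\psi(\cdot,r),\qquad q(r,\eta)=(1-\eta^2\cosh^{-2}r)^{1/2}.$$
The eigenvalue equation gives, for $|r|\leq1$,
$$h^2f''+q(r,hD_s)^2f=O_{L^2}(h^2)+\beta(hD_s)e,$$
where $e$ is polynomially bounded and supported in $\{s\in\supp\chi'\}$.

Near $\supp\beta$, the functions $w_\pm=q^{-1/2}\exp(\pm\frac ih\int_0^rq\,dr')$ satisfy $h^2w_\pm''+q^2w_\pm=O(h^2)$. Cut them off to a neighborhood of $\supp\beta$ and regard them as Fourier multipliers in $s$. Define
$$F_\pm=w_\pm\,hf'-hw_\pm'\,f.$$
Then
\begin{equation}\label{WRONSK}
2if=w_+F_--w_-F_+,\qquad F_\pm'=O_{L^2}(h)+h^{-1}w_\pm\beta(hD_s)e.
\end{equation}
The multipliers $w_\pm$ and $hw_\pm'$ are bounded on $L^2(\R)$. By non-stationary phase, their kernels are $O(h^\infty\langle s-s'\rangle^{-\infty})$ for $|s-s'|\geq\delta$, provided that $|r|\leq r_0(\delta)$. Thus $\chi_1w_\pm\beta(hD_s)e=O(h^\infty)$ for small $r_0$, and \eqref{WRONSK} gives, for $|r|\leq r_0$,
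\begin{align*}
\|\chi_0f(r)\|_{L^2(\R)}&\leq C\sum_\pm\|\chi_1F_\pm(r)\|_{L^2(\R)}+Ch\leq C\sum_\pm\|\chi_1F_\pm(0)\|_{L^2(\R)}+Ch\\
&\leq C\big(\ncal(\psi|_\ell)+\ncal(h\partial_r\psi|_\ell)+h\big).
\end{align*}
Integrate in $r$. The symbol $\chi_0\beta\chi$ is elliptic on $\supp a$, so the lemma follows.
\end{proof}

\subsection{Words}
We treat the two kinds of data together. Put
$$\begin{array}{lll}
E=\ncal(\phi|_\ell)+h,&\quad\varsigma(g)=\operatorname{sgn}\det g&\quad\text{(Dirichlet case)},\\[3pt]
E=\ncal(h\partial_r\phi|_\ell)+h,&\quad\varsigma(g)=1&\quad\text{(Neumann case)}.
\end{array}$$

\begin{lemma}\label{WORDS}
If $g\in\lcal(W)$ and $a$ lies over $W$, then $\|\Op(a)(\phi\circ g-\phi)\|\leq C_{a,g}E$.
\end{lemma}

\begin{proof}
The function $\psi=\phi\circ R-\varsigma(R)\phi$ has Cauchy data $(2\phi|_\ell,0)$ in the Dirichlet case and $(0,-2h\partial_r\phi|_\ell)$ in the Neumann case. By Lemma \ref{CAUCHY}, $\|\Op(b)\psi\|\leq C_bE$ whenever $b$ lies over $O$.

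After a partition of unity, we may assume that a single factorization $g=s_N\cdots s_1$ is admissible on $\supp a\cap S^*\HH$. Put $p_j=s_j\cdots s_1$ and $p_0=1$. Since $\varsigma(g)=1$,
\begin{equation}\label{TELE}
\phi\circ g-\phi=\sum_{j=1}^N\varsigma(p_j)\,\big(\phi\circ s_j-\varsigma(s_j)\phi\big)\circ p_{j-1}.
\end{equation}
The terms with $s_j\in\Gamma$ vanish. The others are $\pm\psi\circ p_{j-1}$, and for these $p_{j-1}\supp a$ lies over $O$. Apply (A1).
\end{proof}

The following proposition is proved in Sections \ref{LOGSECT} and \ref{ALGSECT}.

\begin{proposition}\label{MAINPROP}
If $H$ is not a mirror, then $E\geq c\,\kappa(\lambda)$ for all large $\lambda$.
\end{proposition}

\subsection{Proof of Theorem \ref{main1}, Theorem \ref{main2} and Corollary \ref{EIGCOR}}
For Theorem \ref{main1}, take $\chi$ supported in the segment which defines $H$. Then $\ncal(f)\leq C\|f\|_{L^2(H)}$, and the term $h$ in $E$ is negligible compared with $\kappa(\lambda)$.

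For Theorem \ref{main2}, take $\beta,\wt\beta\in C_0^\infty((c_1,c_2))$ with $\wt\beta=1$ near $\supp\beta$. For $L$-periodic $f$,
\begin{equation}\label{PERIODIC}
\ncal(f)\leq C\|\wt\beta(hD_s)f\|_{L^2(H)}+O(h^\infty)\|f\|_{L^2(H)},
\end{equation}
and $\wt\beta(hD_s)$ multiplies $a_n$ by $\wt\beta(2\pi hn/L)$. This gives the lower bound in \eqref{WINDOW}. For the upper bound, take $\beta=1$ on $[c_1,c_2]$ and use \eqref{WRONSK} for $s\in\R/L\Z$, with $\chi=1$ and $e=0$. It bounds $\|f(0)\|_{L^2(H)}$ by $C\sum_\pm\|F_\pm\|_{L^2(|r|\leq1)}+Ch$, which is $O(1)$.

If $H$ is not a mirror, the first assertion of Corollary \ref{EIGCOR} follows from Theorem \ref{main2}. If it is a mirror, then $\psi=\phi\circ R+\phi$ is an eigenfunction on the compact surface $M'=(\Gamma\cap R\Gamma R)\backslash\HH$. When the coefficients in the window vanish, \eqref{PERIODIC}, Lemma \ref{CAUCHY} and the Dyatlov--Jin theorem (A2) on $M'$ give $\|\psi\|_{L^2(M')}\leq Ch\|\psi\|_{L^2(M')}$. Hence $\psi=0$ for small $h$, and $\phi|_H=0$. Finally, an eigenfunction of $H$ misses one of the two windows $[\frac15,\frac25]$ and $[\frac35,\frac45]$. \qed

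\section{Reflected geodesics: proof of Theorem \ref{main3}}\label{DENSESECT}

We write $\gfrak=\mathfrak{sl}_2(\R)$. Null sets in $X$ and $\partial\HH$ refer to the Lebesgue class.

\subsection{Pseudogroups}
Let $Y$ be $X$ or $\partial\HH$. By a \emph{pseudogroup} on $Y$ we mean a family of open sets $D(g)\subset Y$, indexed by $g\in\wt G$, such that
$$D(\gamma)=Y\quad(\gamma\in\Gamma),\qquad D(g^{-1})=gD(g),\qquad D(g)\cap g^{-1}D(g')\subset D(g'g).$$
Definition \ref{DOMDEF} gives an example. For any pseudogroup we define $\lcal(W)$ as in that definition. The axioms imply the following rule.
\begin{equation}\label{RULE}
\begin{minipage}{0.85\textwidth}
Let $U\ni1$ be open in $G$, with $UW'\subset W$. If $g_1,\dots,g_N\in\lcal(W)$ and all partial products $g_j\cdots g_1$ lie in $U$, then $g_N\cdots g_1\in\lcal(W')$.
\end{minipage}
\end{equation}
By approximating each factor, the same rule holds for the closures of $\lcal(W)$ and $\lcal(W')$.

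Call a pseudogroup \emph{locally finite} if, for each non-empty open $W\subset Y$, the set $\{g\in\wt G:W\subset D(g)\}$ is a finite union of cosets $\Gamma g$.

\begin{lemma}\label{DICHOTOMY}
If a pseudogroup is not locally finite, then $\lcal(W)$ is dense in a neighborhood of the identity for some non-empty open $W$.
\end{lemma}

\begin{proof}
Since $\Gamma\backslash\wt G$ is compact, there is a convergent sequence of distinct elements $g_j$ whose domains contain a common open set. Then $u_j=g_{j+1}g_j^{-1}$ tends to $1$ and differs from $1$. There is a non-empty open set $W_0$ with $u_j^{\pm1}\in\lcal(W_0)$ for all large $j$.

For $y\in Y$, let $\lfrak(y)$ be the set of $Z\in\gfrak$ such that, for some neighborhood $W$ of $y$, the closure of $\lcal(W)$ contains $\exp tZ$ for all small $|t|$. By \eqref{RULE} and the Trotter product formula, $\lfrak(y)$ is a linear subspace. Write $u_j=\exp Z_j$ and pass to a subsequence with $Z_j/|Z_j|\to Z$. The powers $u_j^{\lfloor t/|Z_j|\rfloor}$ converge to $\exp tZ$, so \eqref{RULE} gives $\lfrak(y)\neq0$ on $W_0$.

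We have $\lfrak(\gamma y)=\Ad(\gamma)\lfrak(y)$ for $\gamma\in\Gamma$, and $\lfrak(y)\subset\lfrak(y')$ for $y'$ near $y$. Near a point where its dimension is maximal, $\lfrak$ is therefore a constant subspace $\lfrak_0\neq0$. This subspace is preserved by every $\gamma\in\Gamma$ which has a fixed point in that neighborhood. Axes of elements of $\Gamma$ are dense in $X$, so there are two such elements with different axes. They generate a non-elementary group, which acts irreducibly on $\gfrak$. Hence $\lfrak_0=\gfrak$. Now apply \eqref{RULE} to the products $\exp t_1Y_1\exp t_2Y_2\exp t_3Y_3$, where $Y_1,Y_2,Y_3$ is a basis of $\gfrak$.
\end{proof}

For the rest of this section, suppose that $\Lambda$ is not discrete and that the pseudogroup of Definition \ref{DOMDEF} is locally finite. By Lemma \ref{DICHOTOMY}, it suffices to reach a contradiction.

\subsection{A representation over a local field}
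The group $\Lambda^+=\Lambda\cap G$ is generated by $\Gamma$ and $R\Gamma R$. The Lie algebra of its closure is non-zero and $\Ad(\Gamma)$-invariant, so $\Lambda^+$ is dense in $G$. By Selberg's lemma it has a torsion-free subgroup of finite index, which is again dense. Elliptic elements form an open set, so $\Lambda^+$ contains an elliptic element $e$ of infinite order.

The ratio $\zeta$ of the eigenvalues of $e$ is not a root of unity. Apply Tits' lemma (A3) to the field generated by $\zeta$ and the entries of generators of $\Lambda$. We obtain a local field $k$ and a faithful representation
\begin{equation}\label{SIGMA}
\sigma:\Lambda\to PGL_2(k)\quad\text{such that the powers of $\sigma(e)$ are unbounded}.
\end{equation}
Put $\PP=\PP^1(k)$. Since $\Gamma$ is not virtually solvable, $\sigma(\Gamma)$ has no finite orbit in $\PP$.

\begin{lemma}\label{EQUIV}
There is a measurable map $\nu:X\to\Prob(\PP)$ such that, for every $g\in\Lambda$,
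$$\nu(gx)=\sigma(g)\nu(x)\quad\text{for almost every }x\in D(g).$$
\end{lemma}

\begin{proof}
Fix $x_0\in X$ and a decreasing basis $W_n$ of open neighborhoods of $x_0$. For $y\in\wt G$, put
$$P_n(y)=\{g\in\Lambda:yW_n\subset D(g)\}.$$
The pseudogroup axioms give $P_n(gy)=P_n(y)g^{-1}$ whenever $g\in P_n(y)$. Let $\mathcal F\subset\wt G$ be a Borel fundamental domain for the left action of $\Gamma$. By local finiteness, $Q_n(y)=\{g\in P_n(y):gy\in\mathcal F\}$ is finite and non-empty. Fix $z_0\in\PP$ and define the Borel map
$$\nu_n(y)=\frac1{\#Q_n(y)}\sum_{g\in Q_n(y)}\delta_{\sigma(g)^{-1}z_0}.$$
Then $\nu_n(gy)=\sigma(g)\nu_n(y)$ whenever $g\in P_n(y)$.

The measurable maps $\wt G\to\Prob(\PP)$ form a weak-$*$ compact convex subset of the dual of $L^1(\wt G,C(\PP))$. On any compact subset of $\{y:yx_0\in D(g)\}$, we have $g\in P_n(y)$ for all large $n$. Hence a limit point of $\nu_n$ satisfies
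$$\nu(gy)=\sigma(g)\nu(y)\quad\text{for almost every $y$ with }yx_0\in D(g).$$
The solutions of these equations thus form a non-empty compact convex set. This set is preserved by right translation by the stabilizer of $x_0$, which is the abelian group $\R^*$. The Markov--Kakutani theorem gives a fixed point, which is a map on $X$.
\end{proof}

\subsection{The boundary map}

\begin{lemma}\label{BOUNDARY}
There are a measurable $\Gamma$-equivariant map $\xi:\partial\HH\to\PP$, all of whose fibers are null, and an open interval $I\subset\partial\HH$, such that
\begin{equation}\label{REFL}
\xi(R\omega)=\sigma(R)\xi(\omega)\quad\text{for almost every }\omega\in I.
\end{equation}
\end{lemma}

\begin{proof}
The group $PGL_2(k)$ acts simply transitively on the set $\mathcal T$ of ordered triples of distinct points of $\PP$. So it acts properly and preserves a metric, and the stabilizer of a non-zero finite measure on $\mathcal T$ is compact.

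We first show that $\sigma(\Gamma)$ is unbounded. Otherwise it preserves a metric on $\PP$, hence a Prokhorov metric on $\Prob(\PP)$. By metric ergodicity (A4), $\nu$ is then a constant $\nu_0$. This measure is invariant under $\sigma(\Gamma)$, and also under $\sigma(R)$, because $O\subset D(R)$. Its support is infinite, since there are no finite orbits. Thus $\nu_0^{\otimes3}|_{\mathcal T}$ is a non-zero $\sigma(\Lambda)$-invariant measure, which contradicts \eqref{SIGMA}.

Next, any $\Gamma$-equivariant map $\nu':X\to\Prob(\PP)$ satisfies $\#\supp\nu'(x)\leq2$ almost everywhere. Otherwise, by ergodicity, normalizing $\nu'(x)^{\otimes3}|_{\mathcal T}$ defines an equivariant map $X\to\Prob(\mathcal T)$. By (A4) it is constant, and then $\sigma(\Gamma)$ is bounded.

Let $\xi:\partial\HH\to\Prob(\PP)$ be an equivariant map, as in (A4). Apply the last paragraph to $\frac13(\nu(x)+\xi(x_+)+\xi(x_-))$. If $\supp\xi(\omega)$ had two points for a set of $\omega$ of positive measure, then almost all $\xi(\omega')$ would be supported in one fixed pair of points. This would give a finite orbit. So $\xi$ takes values in $\PP$. It is not constant, so by ergodicity $\xi(x_+)\neq\xi(x_-)$ for almost every $x$. Hence its fibers are null, and
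$$\supp\nu(x)\subset\{\xi(x_+),\xi(x_-)\}\quad\text{almost everywhere}.$$

By ergodicity again, one of these two points belongs to $\supp\nu(x)$ for almost every $x$. By symmetry we may assume that it is $\xi(x_+)$. Choose a product of intervals $I\times J\subset O$. For almost every $x\in I\times J$,
$$\sigma(R)\xi(x_+)\in\supp\nu(Rx)\subset\{\xi(Rx_+),\xi(Rx_-)\}.$$
For fixed $x_+$, the equality $\sigma(R)\xi(x_+)=\xi(Rx_-)$ holds only on a null set of $x_-$. This proves \eqref{REFL}.
\end{proof}

Define a pseudogroup on $\partial\HH$ as follows. Let $D'(g)$ be the union of the open intervals on which $\xi\circ g=\tau\xi$ almost everywhere, for some $\tau\in PGL_2(k)$. Since $\xi$ has null fibers, $\tau$ is uniquely determined, and it is constant on each component of $D'(g)$. By \eqref{REFL}, $I\subset D'(R)$.

\begin{lemma}\label{NOTFINITE}
The pseudogroup $D'$ is not locally finite.
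\end{lemma}

\begin{proof}
We may assume that $\overline I\neq\partial\HH$. Put $\Gamma_I=\{\gamma\in\Gamma:\gamma I\subset I\}$ and $\Gamma_0=\Gamma\cap R\Gamma R$. Suppose that $D'$ is locally finite. For $\gamma\in\Gamma_I$ we have $I\subset D'(R\gamma)$, so only finitely many cosets $\Gamma R\gamma$ occur. Equivalently, $\Gamma_I$ is covered by finitely many cosets $\Gamma_0\gamma$.

We claim that $\Gamma=F\,\Gamma_I\,F\cup F$ for some finite $F\subset\Gamma$. Any sequence of distinct elements of $\Gamma$ has a subsequence $\gamma_j$ which converges to a point $\omega_+$ locally uniformly off a point $\omega_-$. As $\Gamma$ acts minimally on $\partial\HH$, there are $f,f'\in\Gamma$ with $f\omega_+\in I$ and $\omega_-\notin f'\overline I$. Then $f\gamma_jf'\in\Gamma_I$ for large $j$. If the claim failed for each member of an exhaustion of $\Gamma$ by finite sets, we would obtain a sequence contradicting this.

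So $\Gamma$ is covered by a finite set and finitely many cosets of conjugates of $\Gamma_0$. By Neumann's lemma (A3), $\Gamma_0$ has finite index, and hence it acts minimally on $\partial\HH$. The set where the identity \eqref{REFL} holds is $\Gamma_0$-invariant and contains $I$, up to null sets. It therefore has full measure. Thus $D'(g)=\partial\HH$ for all $g\in\Lambda$. Since $[\Lambda:\Gamma]=\infty$, this contradicts local finiteness.
\end{proof}

\subsection{End of the proof}
By Lemmas \ref{DICHOTOMY} and \ref{NOTFINITE}, there is an interval $W$ such that $\{g\in G:W\subset D'(g)\}$ is dense in a neighborhood of $1$. This set is closed. Indeed, let $g_j\to g$ and $\xi\circ g_j=\tau_j\xi$ on $W$. Then $\xi\circ g_j\to\xi\circ g$ in measure, hence almost everywhere along a subsequence. Evaluating at three typical points shows that $\tau_j$ converges, along the subsequence, to some $\tau$ with $\xi\circ g=\tau\xi$ on $W$.

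Finitely many $\Gamma$-translates of $W$ cover $\partial\HH$. So $D'(g)=\partial\HH$ for all $g$ near $1$, and hence for all $g\in G$. We obtain a homomorphism $\tau:G\to PGL_2(k)$ with
$$\xi\circ g=\tau(g)\xi.$$
It is continuous by the argument just given, and $\tau=\sigma$ on $\Gamma$.

For $g$ near $1$ and almost every $\omega$ in a smaller subinterval of $I$, \eqref{REFL} gives
$$\tau(RgR)\sigma(R)\xi(\omega)=\xi(Rg\omega)=\sigma(R)\tau(g)\xi(\omega).$$
Thus $\tau(RgR)=\sigma(R)\tau(g)\sigma(R)^{-1}$ near $1$, and so on all of $G$. It follows that $\tau=\sigma$ on $R\Gamma R$, hence on $\Lambda^+$. But $e$ lies in a compact subgroup of $G$, so the powers of $\tau(e)=\sigma(e)$ are bounded. This contradicts \eqref{SIGMA} and proves Theorem \ref{main3}. \qed

\section{Proof of Proposition \ref{MAINPROP}: the general case}\label{LOGSECT}

Let $W$ be given by Theorem \ref{main3}. After shrinking $W$, the set $\lcal(W)$ contains a symmetric subset $\lcal$ which is dense in a neighborhood of $1$.

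\begin{lemma}\label{SK}
Let $U$ be a neighborhood of $1$ in $G$, and let $\theta>0$. There are a finite set $S\subset\lcal$ and a constant $C$ with the following property. For every sufficiently small $Z\in\gfrak\setminus\{0\}$ there is a word $s_N\cdots s_1=\exp Z'$ in $S$, with all partial products in $U$, such that
$$|Z'-Z|\leq\theta|Z|,\qquad N\leq C\,\big|\log|Z|\big|^3.$$
\end{lemma}

\begin{proof}
We may assume that $\theta$ is small. Let $\delta$ be small in terms of $\theta$ and $U$. By density there is a finite symmetric $S\subset\lcal$, within $O(\delta)$ of $1$, such that one-letter words work for $\delta^3\leq|Z|\leq\delta$.

Let $|Z|<\delta^3$. The bracket of $\gfrak$ is the cross product of $\R^3$ followed by a linear isomorphism. So $Z=[Z_1,Z_2]$ with $|Z_1|=|Z_2|\asymp|Z|^{1/2}$. The commutator of the words for $Z_1$ and $Z_2$ equals $\exp Z^*$, where $|Z^*-Z|\leq C_1\theta|Z|$ and $C_1$ is absolute. If this error exceeds $\theta|Z|$, treat $Z-Z^*$ in the same way and multiply the two commutators. The error is then at most $C_1^2\theta^2|Z|+O(|Z|^2)\leq\theta|Z|$.

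The word for $Z$ is thus a concatenation of at most eight words, or their inverses, for vectors of norm $\asymp_\theta|Z|^{1/2}$. These norms lie between $2|Z|$ and $\delta$. The recursion has depth at most $\log_2|\log|Z||+O(1)$, which gives the bound on $N$. Each step increases the distance of the partial products from $1$ by $O(|Z|^{1/2})$. These increments sum to $O(\delta)$.
\end{proof}

Each $Z\in\gfrak$ is a vector field on $\HH$. Let $p_Z$ be the corresponding function on $T^*\HH$, linear on the fibers. Fix $\rho_0\in S^*\HH$ cotangent to a line in $W$, and fix $Z_0$ with $p_{Z_0}(\rho_0)=\pi$. Choose $\theta$, a relatively compact $U$, and symbols $a,a',b$ such that:
\begin{itemize}
\item $a(\rho_0)\neq0$, and $a'=1$ near $\supp a$;
\item $|e^{ip_Z}-1|\geq1$ on $\supp a'$ whenever $|Z-Z_0|\leq\theta|Z_0|$;
\item $b=1$ near $\overline U\cdot\supp a'$, and $b$ lies over $W$.
\end{itemize}

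Apply Lemma \ref{SK} to $hZ_0$. We get $g=s_N\cdots s_1=\exp(hZ)$, with $|Z-Z_0|\leq\theta|Z_0|$ and $N\leq C|\log h|^3$. Use \eqref{TELE} for this word, whose letters lie in the fixed finite set $S\subset\lcal(W)$. By (A1), uniformly for the partial products in $U$, and by Lemma \ref{WORDS},
$$\|\Op(a')(\phi\circ g-\phi)\|\leq C\sum_{j=1}^N\Big(\|\Op(b)(\phi\circ s_j-\phi)\|+h\Big)\leq C|\log h|^3E.$$

On the other hand, in local coordinates $g$ is the map $z\mapsto z+hZ(z)+O(h^2)$. Hence, uniformly in $Z$,
$$\Op(a')(\phi\circ g-\phi)=\Op\big(a'(e^{ip_Z}-1)\big)\phi+O_{L^2}(h).$$
The symbol on the right is uniformly elliptic on $\supp a$. With the Dyatlov--Jin theorem (A2), we conclude that
$$c\leq\|\Op(a)\phi\|\leq C|\log h|^3E.$$
This proves Proposition \ref{MAINPROP} with $\kappa(\lambda)=(\log\lambda)^{-3}$. \qed

\section{Proof of Proposition \ref{MAINPROP}: the algebraic case}\label{ALGSECT}

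We now assume that $\Lambda$ has algebraic entries. We keep $W$ and $\lcal$ from Section \ref{LOGSECT}. Distances in $G$ are measured by the Hilbert--Schmidt norm in the adjoint representation, and $B_\epsilon$ is the $\epsilon$-ball about $1$.

\subsection{Many small elements}

\begin{lemma}\label{SMALL}
There are a non-empty open set $W'\subset X$ and two free generators $g_1,g_2$ of a subgroup $F\subset\Lambda^+$ with the following property. For every large integer $m$, with $\epsilon=e^{-m/24}$, there is a symmetric set
$$T\subset F\cap\lcal(W')\cap B_\epsilon,\qquad\#T\geq e^{m/9},$$
whose elements have length at most $4m$ in $F$.
\end{lemma}

\begin{proof}
Choose non-empty open sets $W'\Subset W_1\Subset W$, and a ball $U_0$ about $1$ so small that $(U_0U_0^{-1})^3W'\subset W_1$. Arbitrarily near $1$, the set $\lcal$ contains two hyperbolic elements with no common fixed point. They generate a group which is not virtually solvable. By the uniform Tits alternative (A5), two words of universally bounded length in these elements are free generators $g_1,g_2$. By \eqref{RULE} we may therefore arrange that
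$$g_i^{\pm1}\in\lcal(W_1),\qquad|g_i^{\pm1}U_0\cap U_0|\geq0.99\,|U_0|,$$
where $|\cdot|$ is Haar measure.

Let $A$ be the self-adjoint operator on $L^2(U_0)$ given by simple random walk with steps $g_i^{\pm1}$, acting on the left and killed on leaving $U_0$. Then $\langle A1,1\rangle\geq0.99|U_0|$. By the spectral theorem and Jensen's inequality, $\langle A^{2m}1,1\rangle\geq0.99^{2m}|U_0|$. So from some starting point the walk survives $2m$ steps with probability at least $0.99^{2m}$.

By Kesten's bound (A5), each element of $F$ has probability at most $(\sqrt3/2)^{2m}$ at time $2m$. Hence at least $e^{m/4}$ distinct elements of $F$ are given by words of length $2m$ whose partial products all lie in $U_0U_0^{-1}$.

Cover $U_0U_0^{-1}$ by $O(\epsilon^{-3})=O(e^{m/8})$ balls of radius $c\epsilon$, with $c$ small. One ball contains at least $e^{m/9}$ of these elements. Fix one of them, $g_0$, and let $T$ consist of the elements $(g_0^{-1}g)^{\pm1}$, where $g$ runs over all of them. These lie in $B_\epsilon$. They are words of length $4m$ with partial products in $(U_0U_0^{-1})^3$, so \eqref{RULE} gives $T\subset\lcal(W')$.
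\end{proof}

Let $\mu$ be the uniform probability measure on $T$. By Haagerup's inequality (A5), convolution by $\mu$ has norm at most $2(1+4m)^2e^{-m/18}\leq\epsilon$ on $\ell^2(F)$, for large $m$. In particular,
\begin{equation}\label{ATOMS}
\mu^{*2n}(\{g\})\leq\epsilon^{2n}\qquad(g\in F,\ n\geq1).
\end{equation}

\begin{lemma}\label{ESCAPE}
There is $d>0$, independent of $m$, with the following property. Let $\delta$ be small in terms of $m$, and let $n=\lfloor d\log\delta/\log\epsilon\rfloor$. Then $\mu^{*2n}(Q^{(\delta)})\leq\delta^d$ for the $\delta$-neighborhood $Q^{(\delta)}$ of every proper closed connected subgroup $Q\subset G$.
\end{lemma}

\begin{proof}
For $g,g'\in G$, put $t(g,g')=\tr[g,g']-2$, computed with any lifts to $SL_2(\R)$. It vanishes exactly when $g$ and $g'$ have a common complex eigenvector. Since $Q$ is connected and solvable, $t=0$ on $Q\times Q$. Also, $t$ is a polynomial in the entries of $\Ad(g)$ and $\Ad(g')$.

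Let $g,g'\in Q^{(\delta)}\cap\supp\mu^{*2n}$. They have length at most $8mn$ in $F$, so
$$|t(g,g')|\leq e^{C_1mn}\delta.$$
The number $t(g,g')$ lies in a fixed number field. Its denominator and all its conjugates are bounded by $e^{Cmn}$. Taking the norm to $\mathbb Q$ shows that either $t(g,g')=0$ or $|t(g,g')|\geq e^{-C_1mn}$. Here $C_1$ depends only on $g_1$ and $g_2$.

We have $mn\leq24d\log(1/\delta)$. If $48C_1d<1$, it follows that $t(g,g')=0$. Then $\langle g,g'\rangle$ is a solvable subgroup of a free group, so it is cyclic. Thus the elements of $Q^{(\delta)}\cap\supp\mu^{*2n}$ commute pairwise and lie in one cyclic subgroup of $F$. There are at most $16mn+1$ of them. By \eqref{ATOMS},
$$\mu^{*2n}(Q^{(\delta)})\leq(16mn+1)\epsilon^{-2}\delta^{2d}\leq\delta^d$$
for small $\delta$.
\end{proof}

We may now apply the flattening theorem (A6) with $\alpha=1/16$. It gives $c_0$, independent of $m$, such that for all large $m$ and all $h$ small in terms of $m$,
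\begin{equation}\label{FLAT}
\|\mu^{*2n}*P_{h^2}\|_{L^2(G)}\leq h^{-1/8},\qquad n=\Big\lceil\frac{2c_0\log h}{\log\epsilon}\Big\rceil.
\end{equation}
Here $P_\delta=|B_\delta|^{-1}\mathbf 1_{B_\delta}$.

\subsection{Matrix coefficients}
Fix a symbol $a$ with small support which lies over $W'$ and is not identically zero on $S^*\HH$. Put $v=\Op(a)\phi$. This function is supported in a fixed compact set. By (A2) and the symbol calculus,
\begin{equation}\label{VPROP}
c_a\leq\|v\|\leq C,\qquad\|h\nabla v\|\leq C,\qquad\|(h^2\Delta+1)v\|\leq Ch.
\end{equation}
Let $\pi(g)v=v\circ g^{-1}$ and $\Phi(g)=\langle\pi(g)v,v\rangle$.

\begin{lemma}\label{COEFF}
We have $\|\Phi\|_{L^2(G)}\leq Ch^{1/4}$.
\end{lemma}

\begin{proof}
Let $M_r$ be the operator of averaging over circles of radius $r$ in $\HH$. The integral of $v(g^{-1}z)\overline{v(g^{-1}z')}$ over $g\in G$ is a constant multiple of $\langle v,M_rv\rangle$, where $r=d(z,z')$. Hence
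$$\|\Phi\|_{L^2(G)}^2\leq C\iint|v(z)|\,|v(z')|\,\big|\langle v,M_{d(z,z')}v\rangle\big|\,dz\,dz'.$$
At the point $\frac14+t^2$ of the spectrum of $-\Delta$, the operator $M_r$ acts by the spherical function. For bounded $r$, stationary phase shows that this function is $O((1+tr)^{-1/2})$. By \eqref{VPROP}, the part of $v$ with $t\leq(2h)^{-1}$ has norm $O(h)$. So $|\langle v,M_rv\rangle|\leq C(h/r)^{1/2}$ for bounded $r$. Schur's test gives $\|\Phi\|^2_{L^2(G)}\leq Ch^{1/2}$.
\end{proof}

By \eqref{VPROP}, $|\Phi(gu)-\Phi(g)|\leq Ch$ for $u\in B_{h^2}$. Combining this with \eqref{FLAT} and Lemma \ref{COEFF}, we obtain
\begin{equation}\label{UPPER}
\langle\pi(\mu)^{2n}v,v\rangle=\int\Phi\,d\mu^{*2n}\leq\|\Phi\|_{L^2(G)}\|\mu^{*2n}*P_{h^2}\|_{L^2(G)}+Ch\leq Ch^{1/8}.
\end{equation}

\subsection{End of the proof}
Let $g\in T$. Up to $O_{L^2}(h)$,
$$v\circ g-v=\Op(a\circ g-a)(\phi\circ g)+\Op(a)(\phi\circ g-\phi).$$
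We have $\sup|a\circ g-a|\leq C\epsilon$. By (A1) and Lemma \ref{WORDS},
$$\|v\circ g-v\|\leq C_2\epsilon+C_m\big(E+h^{1/2}\big),$$
where $C_2$ is independent of $m$.

Fix $m$ so large that \eqref{FLAT} holds, that $C_2\epsilon\leq c_a/3$, and that
$$\frac{2c_0\log4}{\log(1/\epsilon)}\leq\frac1{16}.$$
Suppose that $E\leq c_a/(3C_m)$ and that $h$ is small. Then $\|v\circ g-v\|\leq\|v\|$ for all $g\in T$, and so $\langle\pi(\mu)v,v\rangle\geq\frac12\|v\|^2$. The operator $\pi(\mu)$ is self-adjoint, so Jensen's inequality gives
$$\langle\pi(\mu)^{2n}v,v\rangle\geq4^{-n}\|v\|^2\geq\tfrac14c_a^2\,h^{1/16}.$$
For small $h$ this contradicts \eqref{UPPER}. Hence $E>c_a/(3C_m)$ for all large $\lambda$. This completes the proof of Proposition \ref{MAINPROP}, and with it the proofs of Theorems \ref{main1} and \ref{main2} and Corollary \ref{EIGCOR}. \qed

\section{Appendix}

We state here the published results used above.

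\subsection{Microlocal estimates}\mbox{}

\noindent{\bf (A1)} \cite[Appendix E]{DZ19}. Let $(h^2\Delta+1)\psi=0$ on $\HH$. If every orbit of the geodesic flow through $\supp a\cap S^*\HH$ meets $\{b\neq0\}$, then
$$\|\Op(a)\psi\|\leq C\|\Op(b)\psi\|+Ch\|\psi\|_{L^2(K)}.$$
If $U\subset\wt G$ is compact and $b\neq0$ on $U\cdot\supp a$, the same bound holds with $\psi\circ g$ on the left side, uniformly for $g\in U$. Also, $\|\Op(a)\|\leq C\sup|a|+O(h^{1/2})$.

\medskip
\noindent{\bf (A2)} \cite[Theorem 2]{DJ}. Let $M$ be a compact connected hyperbolic surface, and let $a\in C_0^\infty(T^*M)$ be not identically zero on $S^*M$. There is $C$ such that $\|u\|_{L^2(M)}\leq C\|\Op(a)u\|_{L^2(M)}$ for all small $h$ and all solutions of $(h^2\Delta+1)u=0$.

\subsection{Groups and boundaries}\mbox{}

\noindent{\bf (A3)} If $\zeta\neq0$ lies in a finitely generated field and is not a root of unity, then the field embeds in a local field in which $|\zeta|\neq1$ \cite[Lemma 4.1]{T}. If a group is a finite union of cosets of subgroups, then one of the subgroups has finite index \cite{N}.

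\medskip
\noindent{\bf (A4)} Every measurable $\Gamma$-equivariant map from $X$ to a separable metric space with an isometric $\Gamma$-action is almost everywhere constant. This is a form of the Mautner phenomenon \cite[\S2]{BF}. In particular, $\Gamma$ acts ergodically on $X$. For every compact metrizable $\Gamma$-space $Y$, there is a measurable equivariant map $\partial\HH\to\Prob(Y)$ \cite[\S4.3]{Zi}.

\medskip
\noindent{\bf (A5)} There is an integer $N$ with the following property. If $S\ni1$ is a finite symmetric subset of $GL_2(\mathbb C)$ generating a group which is not virtually solvable, then $S^N$ contains two free generators of a free group \cite{Br}. On the free group $F$ of rank two, the simple random walk operator has norm $\sqrt3/2$ on $\ell^2(F)$ \cite{K}. Convolution by a function $f$ has norm at most $2\big(\sum_g|f(g)|^2(1+|g|)^4\big)^{1/2}$, where $|g|$ is word length \cite[Lemma 1.5]{Ha}.

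\subsection{Flattening}\mbox{}

\noindent{\bf (A6)} \cite[Corollary 4.2]{BIS}. Given $d_1,d_2,\alpha>0$, there are $\epsilon_0,c_0>0$ such that the following holds. Let $\epsilon<\epsilon_0$, and let $\mu$ be a symmetric probability measure on $G$ supported in $B_\epsilon$. Suppose that, for all sufficiently small $\delta$ and all proper closed connected subgroups $Q$,
$$\mu^{*2n}(Q^{(\delta)})\leq\delta^{d_1},\qquad\text{where }n=\lfloor d_2\log\delta/\log\epsilon\rfloor.$$
Then $\|\mu^{*n}*P_\delta\|_{L^2(G)}\leq\delta^{-\alpha}$ for all sufficiently small $\delta$ and all integers $n\geq c_0\log\delta/\log\epsilon$.

\end{document}
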